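# Edge-monotone Graph Properties with a Sparse Witness Are Almost Evasive

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how many adjacency queries a deterministic algorithm needs to decide whether an $n$-vertex graph satisfies an edge-monotone property $\Phi$. Karp conjectured that all $\binom n2$ queries are needed whenever $\Phi$ is nontrivial. This is known for prime powers $n$. For general $n$, the best published bound guarantees only two thirds of the queries.

We prove the conjecture up to a factor $1-o(1)$, for all $n$, for every property that is violated by some graph of maximum degree at most $n^{1/9}$. In particular, this covers every property whose threshold in the random graph is at most $n^{-0.9}$ or at least $1-n^{-0.9}$. The proof applies a fixed-point theorem repeatedly to reshape a violating graph until it has small bandwidth. The conjecture and its asymptotic form remain open for general properties.

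## 1 Introduction

A basic question about a graph property is how much of a graph one must inspect to decide it. Formally, a *graph property* is an isomorphism-invariant function $\Phi$ from graphs to $\{0,1\}$. It is *edge-monotone* if it is closed under deleting edges, and *nontrivial on $n$* if it is not constant on $n$-vertex graphs. We write $D(\Phi,n)$ for the number of adaptive adjacency queries needed in the worst case to evaluate $\Phi$ on $n$-vertex graphs.

**Conjecture 1.1 (Karp).** *If $\Phi$ is edge-monotone and nontrivial on $n$, then $\Phi$ is evasive, that is, $D(\Phi,n)=\binom n2$.*

The conjecture is closely tied to counting small induced subgraphs. Döring, Marx, and Wellnitz [DMW24] showed that counting is #W[1]-hard for every edge-monotone property that is nontrivial on infinitely many sizes. Their proof analyzes the same simplicial complexes that govern Conjecture 1.1. In both settings, the main difficulty is a number of vertices that is not a prime power.

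For Conjecture 1.1, this difficulty costs a constant factor. Kahn, Saks, and Sturtevant [KSS84] settled prime powers. For general $n$, the best published bound is $(2/3-o(1))\binom n2$, due to Scheidweiler and Triesch [ST13]. Although there is always a prime close to $n$, fixing the edges at the few surplus vertices may already decide $\Phi$.

We overcome this obstacle under an assumption on a single graph. A *witness* is an $n$-vertex graph $H$ with $\Phi(H)=0$.

**Main Theorem 1.** *For every $\varepsilon>0$, there is an $n_0$ such that the following holds for all $n\ge n_0$. Let $\Phi$ denote an edge-monotone property that is nontrivial on $n$. Suppose that some witness*

1. *has maximum degree at most $n^{1/9}$, or*
2. *contains at least $n^{0.77}$ vertices at pairwise distance at least $5$.*

*Then $D(\Phi,n)\ge(1-\varepsilon)\binom n2$.*

The number $n_0$ does not depend on $\Phi$, and no relation between different values of $n$ is required.

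**Example 1.2.** Main Theorem 1 applies to every nontrivial edge-monotone property that implies one of the following.

- $G$ is not Hamiltonian. A cycle is a witness.
- $G$ is disconnected or has diameter greater than $20$. A tree of depth $10$ and maximum degree at most $n^{1/9}$ is a witness.
- $G$ contains no copy of a given $n$-vertex graph of bounded degree.

The assumption can also be checked on the random graph $G(n,\pi)$.

**Corollary 1.3.** *Let $\Phi$ denote an edge-monotone property that is nontrivial on $n$, and let $\pi$ denote the edge probability at which $G(n,\pi)$ satisfies $\Phi$ with probability $1/2$. If $\min(\pi,1-\pi)\le n^{-0.9}$, then $D(\Phi,n)\ge(1-o(1))\binom n2$.*

*Proof.* Suppose that $\pi\le n^{-0.9}$. By the Chernoff bound, $G(n,\pi)$ has maximum degree at most $n^{1/9}$ with probability $1-o(1)$. Hence some witness does. If $1-\pi\le n^{-0.9}$, apply this argument to the property $G\mapsto1-\Phi(\overline G)$. It is edge-monotone, nontrivial on $n$, and has the same query complexity. ∎

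Our result falls short of Conjecture 1.1 in two ways. It loses $o(n^2)$ queries, and it needs a suitable witness for $\Phi$ or for the dual property just used. Further, we work with homology rather than with the Euler characteristic alone, so we obtain no new lower bound for the counting problem.

### 1.1 Prior Work

We list the results closest to ours.

(a) Rivest and Vuillemin [RV76] proved $D(\Phi,n)=\Omega(n^2)$, with constant $1/16$. The constant was raised to $1/9$ [KK80], $1/4$ [KSS84], $8/25$ [KT10], and $1/3$ [ST13]. Conjecture 1.1 predicts $1/2$.

(b) Kahn, Saks, and Sturtevant [KSS84] introduced the topological method that we use. Yao [Yao88] applied it to bipartite graphs with a fixed bipartition. Triesch [Tri96] applied it to properties that imply bipartiteness.

(c) For the property of excluding a fixed subgraph, Chakrabarti, Khot, and Shi [CKS01] proved the bound $\binom n2-O(n)$. Babai, Banerjee, Kulkarni, and Naik [BBKN10] improved it to $\binom n2-O(1)$.

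(d) Evasiveness is known for large $n$ if *every* graph that *satisfies* $\Phi$ is sufficiently sparse [BBKN10, Shp14]. We assume instead that *one* graph that *violates* $\Phi$ is sparse.

(e) For randomized algorithms, Friedgut, Kahn, and Wigderson [FKW02] proved nearly quadratic bounds for thresholds close to $1/n$. Sun and Wang [SW26] proved an $\Omega(n^{3/2})$ bound in general, using low-degree witnesses and separated neighborhoods in packing arguments. These methods do not determine a leading constant.

(f) Roth and Schmitt [RS20] brought the topological method to the counting of induced subgraphs. This line of work leads to [DMW24].

### 1.2 High-level Ideas

Suppose that an algorithm saves a constant fraction of the queries. We derive a contradiction from three ideas.

1. **Erasing edges from a witness.** Suppose that a suitable group preserves a witness and has one orbit containing almost all pairs of vertices. Then deleting this orbit leaves a witness. This is a standard use of Oliver's theorem, with a group like those in [KSS84, BBKN10].

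2. **Stretching a witness.** Almost all vertices can be split into blocks whose size and number are powers of one prime. We place the surplus vertices on thin legs attached to the blocks, embed the old witness, and erase all edges between blocks. The new witness has vertices that are farther apart, so the next round can use longer legs.

3. **A sphere among the fixed points.** Long legs yield a witness of small bandwidth. Such a witness embeds into every connected arrangement of a few large cliques. This exposes a sphere as a retract of a fixed-point complex that ought to be acyclic.

Alternating between restrictions and embeddings is in the spirit of [KK80, KT10, ST13]. The sphere in (3) is a classical one in the complex of disconnected graphs; see [BBLSW99]. Our main new ingredient is the iteration in (2).

## 2 Technical Overview

#### Restrictions and Fixed Points

Fix a set $B$ of pairs to be edges, leave a disjoint set $F$ of pairs free, and fix all other pairs to be non-edges. The choices that satisfy $\Phi$ form the family
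$$\Delta(B,F):=\{S\subseteq F:\Phi(B\cup S)=1\}.$$
If $\Phi(B)=1$ and $D(\Phi,n)<|F|$, then this family is a contractible simplicial complex. Every set $F$ that we use contains almost all pairs.

#### Witnesses of Small Bandwidth

In Section 4, we split the vertices into $K$ cliques, each containing a core of the same prime size. We rotate the cores independently, as in the product construction of [DMW24]. The fixed points correspond to graphs on $K$ vertices.

The cliques have different sizes, so the resulting complex need not be symmetric. A witness of small bandwidth makes up for this: it forces every graph in the complex to be disconnected. Since the complex also contains every proper subgraph of a spanning star, it is not acyclic (Theorem 4.3).

#### Spiders and Probes

In Section 5, we produce such a witness. A *spider* of depth $R$ has a center and isomorphic legs. Each leg is a chain of $2R$ cliques with a large block in the middle. Embedding a witness into a spider with completely joined blocks requires many disjoint, layered neighborhoods of depth $R$, which we call *probes*.

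The witness in Main Theorem 1 supplies probes of depth $2$. Each leg of a spider of depth $R$, read from its tip, is a probe of depth $2R-1$. Thus we obtain witnesses that are spiders of depths $2,3,5,9,\dots$ (Lemma 5.5).

## 3 Additional Preliminaries

#### Graphs

We write $[K]:=\{1,\dots,K\}$ and identify a graph on a given vertex set with its edge set. We write $K_s$ for the complete graph and $\mathrm{IS}_s$ for the edgeless graph on $s$ vertices, and $\uplus$ for disjoint union. The set $N[X]$ consists of $X$ and all neighbors of vertices in $X$. A graph has *bandwidth* at most $w$ if its vertices can be ordered so that the positions of adjacent vertices differ by at most $w$.

From now on, $\Phi$ is edge-monotone and nontrivial on $n$. Thus $\mathrm{IS}_n$ is not a witness, and every $n$-vertex graph that contains a copy of a witness is a witness. Asymptotic notation refers to $n\to\infty$ and never depends on $\Phi$.

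#### Complexes and Group Actions

A *complex* on a finite set $F$ is a nonempty family $\Delta$ of subsets of $F$ that is closed under taking subsets. It is *$\mathbb F_p$-acyclic* if its reduced homology over $\mathbb F_p$ vanishes. The complex $\{\varnothing\}$ is not acyclic.

**Theorem 3.1 ([KSS84]).** *If membership of a set $S\subseteq F$ in a complex $\Delta$ can be decided with fewer than $|F|$ queries to $S$, then $\Delta$ is contractible. In particular, it is $\mathbb F_p$-acyclic for every prime $p$.*

Let a group $\Gamma$ act on $F$ and preserve $\Delta$. The *fixed-point complex* $\Delta^\Gamma$ consists of the sets of orbits whose union lies in $\Delta$. We call $\Gamma$ *$p$-by-cyclic* if it has a normal $p$-subgroup with cyclic quotient.

**Theorem 3.2 ([Smi41, Oli75]; see [KSS84]).** *Let $\Delta$ denote an $\mathbb F_p$-acyclic complex preserved by a finite group $\Gamma$.*

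1. *If $\Gamma$ is a $p$-group, then $\Delta^\Gamma$ is $\mathbb F_p$-acyclic.*
2. *If $\Gamma$ is $p$-by-cyclic, then some orbit of $\Gamma$ belongs to $\Delta$.*

#### Primes

**Theorem 3.3 ([BHP01]).** *For all sufficiently large $x$, the interval $[x-x^{0.525},x]$ contains a prime.*

## 4 Fixed Points and Witnesses of Small Bandwidth

### 4.1 Erasing an Orbit

**Lemma 4.1.** *Let $B$ and $F$ denote disjoint sets of pairs with $|F|>D(\Phi,n)$. Suppose that a $p$-by-cyclic group of vertex permutations preserves $B$ and has $F$ as an orbit. If $B\cup F$ is a witness, then so is $B$.*

*Proof.* Suppose that $\Phi(B)=1$. Then $\Delta(B,F)$ is a complex, and the group preserves it. An algorithm for $\Phi$ decides membership with fewer than $|F|$ queries. By Theorems 3.1 and 3.2(2), the only orbit $F$ belongs to the complex. Hence $B\cup F$ is not a witness. ∎

**Lemma 4.2.** *Let $q$ denote a prime with $n/2\le q\le n$ and $\binom q2>D(\Phi,n)$. Then $K_{n-q}\uplus K_q$ satisfies $\Phi$.*

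*Proof.* Identify $q$ vertices with $\mathbb F_q$ and fix the others. The maps $x\mapsto ax+b$ with $a\ne0$ form a $q$-by-cyclic group that is transitive on the pairs in $\mathbb F_q$.

If $K_{n-q}\uplus K_q$ is a witness, then Lemma 4.1 shows that $K_{n-q}\uplus\mathrm{IS}_q$ is a witness. As $n-q\le q$, so is $K_q\uplus\mathrm{IS}_{n-q}$. A second application of Lemma 4.1 shows that $\mathrm{IS}_n$ is a witness, a contradiction. ∎

### 4.2 A Sphere in the Fixed-point Complex

**Theorem 4.3.** *Fix an integer $K\ge3$ and let $n$ be sufficiently large. If $\Phi$ has a witness of bandwidth at most $n/(10K^2)$, then $D(\Phi,n)\ge(1-2/K)\binom n2$.*

*Proof.* Suppose that $D(\Phi,n)<(1-2/K)\binom n2$. By Theorem 3.3, we can choose primes $p$ and $q$ with
$$(1-o(1))\,n/K\le p\le n-q\le n/K.$$
Partition the vertices into sets $V_1,\dots,V_K$ with $|V_i|=n-q$ for all $i\ge2$. Then $|V_1|\ge n-q$. In each $V_i$, choose a *core* $W_i$ of $p$ vertices.

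Let $B$ denote the union of the cliques on the sets $V_i$, and let $F$ denote the set of pairs between different cores. We have
$$|F|=\Big(1-\frac1K-o(1)\Big)\binom n2\qquad\text{and}\qquad\binom q2=\Big(\Big(1-\frac1K\Big)^2+o(1)\Big)\binom n2.$$
For large $n$, both numbers exceed $D(\Phi,n)$.

For a graph $T$ on $[K]$, write $G_T$ for the graph obtained from $B$ by completely joining $W_i$ to $W_j$ for each edge $\{i,j\}$ of $T$.

**Claim 4.4.** *If some vertex $i\ge2$ is isolated in $T$, then $\Phi(G_T)=1$.*

*Proof.* The graph $G_T$ is contained in $K_{n-q}\uplus K_q$, so Lemma 4.2 applies. ◁

**Claim 4.5.** *If $T$ is connected, then $\Phi(G_T)=0$.*

*Proof.* Set $w:=\lfloor n/(10K^2)\rfloor$. Take a walk $i_1,\dots,i_h$ in $T$ that visits every vertex and has $h\le2K$. For each $a\in[h]$, form a sequence $S_a$ of $2w$ vertices of $W_{i_a}$, using no vertex twice. This is possible because $4Kw\le p$. Insert the unused vertices of each $V_i$ into the middle of one sequence $S_a$ with $i_a=i$.

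The concatenation $S_1\cdots S_h$ orders all vertices. Consider two vertices whose positions differ by at most $w$. Either they lie in the same sequence, or they are core vertices in consecutive sequences. In both cases, they are adjacent in $G_T$. Hence $G_T$ contains every $n$-vertex graph of bandwidth at most $w$, including a witness. ◁

By Claim 4.4, we have $\Phi(B)=1$. Thus $\Delta(B,F)$ is $\mathbb F_p$-acyclic by Theorem 3.1. Let $\mathbb Z_p^K$ rotate the cores independently and fix all other vertices. Its orbits on $F$ are the complete bipartite graphs between two cores. By Theorem 3.2(1), the complex
$$\Delta':=\{T:\Phi(G_T)=1\}$$
is $\mathbb F_p$-acyclic.

Let $\Sigma$ denote the complex of proper subsets of $\{2,\dots,K\}$. It is a sphere of dimension $K-3$. By Claim 4.4, the map $i\mapsto\{1,i\}$ is a simplicial map from $\Sigma$ to $\Delta'$.

Conversely, consider the map $\{i,j\}\mapsto\max(i,j)$. If the image of a graph $T$ is all of $\{2,\dots,K\}$, then every vertex other than $1$ has a smaller neighbor, so $T$ is connected. By Claim 4.5, this map is therefore a simplicial map from $\Delta'$ to $\Sigma$.

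The composition of the two maps is the identity on $\Sigma$. Hence the nonzero reduced homology of $\Sigma$ injects into that of $\Delta'$, a contradiction. ∎

## 5 Spiders and Probes

### 5.1 Turning a Witness into a Spider

**Definition 5.1.** Let $p$ denote a prime and let $R\ge2$. A *spider* with $p$ legs and *depth* $R$ is a graph whose vertices are partitioned into a possibly empty *center* $L_0$ and *levels* $L_i^x$ for $x\in\mathbb F_p$ and $i\in[2R]$, subject to the following conditions.

- The size of $L_i^x$ does not depend on $x$, and $|L_{2R}^x|=1$.
- Writing $L_0^x:=L_0$, each set $L_{i-1}^x\cup L_i^x$ is a clique, and there are no other edges.

The set $L_1^x\cup\dots\cup L_{2R}^x$ is *leg $x$*, and $L_R^x$ is its *block*.

**Definition 5.2.** A *probe of depth $R$* in a graph is a sequence of disjoint vertex sets $P_0,\dots,P_R$ with $|P_0|=1$ and
$$N[P_i]\subseteq P_{i-1}\cup P_i\cup P_{i+1}\qquad\text{for all }0\le i<R,$$
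where $P_{-1}:=\varnothing$. The vertex in $P_0$ is its *apex*. Its *profile* is the sequence $(|P_0|,\dots,|P_{R-2}|)$.

For example, the sets of vertices at distance $0$, $1$, and $2$ from a vertex form a probe of depth $2$. All such probes have the same profile.

**Lemma 5.3.** *Let $p$ denote a prime, let $m$ denote a power of $p$, and write $n=pm+ps+\rho$ with $s\ge0$ and $0\le\rho<p$. Let $R\ge2$ and assume that $\binom p2m^2>D(\Phi,n)$. Suppose that a witness $H$ contains*

- *$(R+1)p$ probes of depth $R$ with a common profile, each with at most $s/(3R)$ vertices, and*
- *$2p$ vertex sets $X$, each with $|X|\ge s$ and $|N[X]|\le m/3$,*

*such that the probes and the sets $N[X]$ are all pairwise disjoint. Then some spider with $p$ legs, depth $R$, and blocks of size $m$ is a witness.*

*Proof.* We distribute the vertices of $H$ over a center and levels. Call $\rho$ of the legs *special*. Give each leg $R+1$ of the probes, numbered $0,\dots,R$, and two of the sets $X$. Write $b$ for the largest number of vertices in a probe.

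In each leg, place the probes as follows, where level $0$ is the center.

- For probe $R$, put $P_i$ into level $2R-i$ for all $i\ge0$.
- For probe $t<R$, put $P_i$ into level $\min(t+i,R)$ for all $i\ge1$. Put the apex into level $t$ if the leg is special, and into level $t+1$ otherwise.

The center receives exactly $\rho$ vertices. Each of the levels $1,\dots,R-1$ receives exactly one apex, whether or not the leg is special. Levels other than $R-1$, $R$, and $R+1$ receive only sets $P_i$ with $i\le R-2$. Hence their sizes agree across the legs.

Next, use vertices of the first set $X$ of each leg to fill level $R-1$ to exactly $Rb$ vertices. The leg now has at most $Rb+(R+1)b\le s$ vertices outside its block. Use vertices of the second set $X$ to fill level $R+1$ until this number is exactly $s$. Now the sizes of levels $R-1$ and $R+1$ also agree across the legs. Put all unused vertices of the two sets $N[X]$ into the block of the leg.

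So far, each block has at most $(R+1)b+2m/3\le m$ vertices, since $(R+1)b\le s\le m/3$. Exactly $ps+\rho=n-pm$ vertices have been placed outside the blocks. We may thus distribute the remaining vertices so that each block has exactly $m$ vertices.

Let $B$ denote the spider defined by this partition, and let $F$ denote the set of pairs between different blocks.

**Claim 5.4.** *We have $H\subseteq B\cup F$.*

*Proof.* Any two block vertices are adjacent in $B\cup F$. Consider a vertex $v$ outside the blocks.

If $v$ comes from a set $X$, then its neighbors lie in its own level or in the adjacent block.

Otherwise, $v$ lies in a set $P_i$ of a probe with $i<R$. Its neighbors lie in $P_{i-1}\cup P_i\cup P_{i+1}$. Consecutive sets of a probe were placed in equal or consecutive levels of one leg. In both cases, all edges at $v$ belong to $B$. ◁

By Claim 5.4, $B\cup F$ is a witness. Identify block $x$ with $\{x\}\times\mathbb Z_m$. Identify the rest of leg $x$ with $\{x\}\times[s]$, so that the second coordinate determines the level. For $a\in\mathbb F_p^*$, $c\in\mathbb F_p$, and any function $g\colon\mathbb F_p\to\mathbb Z_m$, consider the permutation that fixes the center and acts by
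$$(x,y)\mapsto(ax+c,\;y+g(x))\quad\text{on the blocks},\qquad(x,u)\mapsto(ax+c,\;u)\quad\text{elsewhere}.$$

These permutations form a group that preserves $B$. Those with $a=1$ form a normal subgroup of order $p\,m^p$, with cyclic quotient $\mathbb F_p^*$. Hence the group is $p$-by-cyclic.

The group is transitive on $F$: the affine maps are transitive on pairs of distinct blocks, and $g$ shifts the blocks independently. As $|F|=\binom p2m^2>D(\Phi,n)$, Lemma 4.1 shows that $B$ is a witness. ∎

### 5.2 Growing the Legs

For each fixed integer $t\ge1$, set $z_t:=n^{1/2^t}$. For large $n$, Theorem 3.3 provides a prime $p_t$ with
$$z_t-2z_t^{0.525}\le p_t\le z_t-z_t^{0.525}.$$
Define
$$m_t:=p_t^{\,2^t-1},\qquad r_t:=n-p_tm_t,\qquad s_t:=\lfloor r_t/p_t\rfloor,\qquad R_t:=2^{t-1}+1.$$
Since $r_t=z_t^{2^t}-p_t^{2^t}$, we obtain
$$p_t=\Theta(z_t),\qquad m_t=\Theta(n/z_t),\qquad r_t=\Theta(nz_t^{-0.475}),\qquad s_t=\Theta(nz_t^{-1.475}).\tag{1}$$
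In particular, $\binom{p_t}2m_t^2=(1-o(1))\binom n2$.

**Lemma 5.5.** *Fix $\varepsilon>0$ and $t\ge1$, and let $n$ be sufficiently large. Suppose that $D(\Phi,n)<(1-\varepsilon)\binom n2$ and that $\Phi$ has a witness as in Main Theorem 1. Then some spider with $p_t$ legs, depth $R_t$, and blocks of size $m_t$ is a witness.*

*Proof.* We use induction on $t$ and apply Lemma 5.3 in each step. Its assumption on $D(\Phi,n)$ holds for large $n$, so it suffices to find the probes and the sets $X$.

For $t=1$, we have $R_1=2$, $p_1=m_1=\Theta(n^{1/2})$, and $s_1=\Theta(n^{0.2625})$. We need $3p_1$ probes and $2p_1$ sets of $s_1$ vertices each. Observe that $p_1s_1=O(n^{0.7625})$.

First, suppose that the witness has maximum degree at most $n^{1/9}$. Balls of radius $4$ have $O(n^{4/9})$ vertices, and $p_1n^{4/9}=o(n)$. Hence we can greedily choose $3p_1$ vertices at pairwise distance at least $5$. Their balls of radius $2$ are disjoint probes with $O(n^{2/9})=o(s_1)$ vertices each.

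All but $o(n)$ vertices have distance at least $5$ from these apexes. Among them, greedily choose $2p_1s_1$ vertices at pairwise distance at least $3$. This is possible because $p_1s_1n^{2/9}=o(n)$. Split these vertices into sets $X$ of size $s_1$. The sets $N[X]$ are disjoint from each other and from the probes. Each has $O(s_1n^{1/9})=o(m_1)$ vertices.

Second, suppose that the witness has at least $n^{0.77}$ vertices at pairwise distance at least $5$. Their balls of radius $2$ are disjoint, so at least half of these balls have at most $2n^{0.23}=o(s_1)$ vertices. Use $3p_1$ of the small balls as probes. Use the centers of $2p_1s_1$ further small balls to form the sets $X$. Then $|N[X]|=O(n^{0.4925})=o(m_1)$. This completes the case $t=1$.

Now consider a spider as in the statement for some $t$, and write $z:=z_t$. Since $z_{t+1}=z^{1/2}$, equation (1) gives
$$p_{t+1}=\Theta(z^{1/2}),\qquad m_{t+1}=\Theta(nz^{-1/2}),\qquad s_{t+1}=\Theta(nz^{-0.7375}).$$

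The levels $L^x_{2R_t},\dots,L^x_1$ of a leg, in this order, form a probe of depth $2R_t-1=R_{t+1}$. These probes have a common profile. Each has at most $n/p_t=o(s_{t+1})$ vertices.

For each set $X$, take the union of the blocks of $h:=\lceil s_{t+1}/m_t\rceil=O(z^{0.2625})$ legs. As $R_t\ge2$, the set $N[X]$ lies within these legs. Thus
$$|X|\ge s_{t+1}\qquad\text{and}\qquad|N[X]|\le hn/p_t=O(s_{t+1})=o(m_{t+1}).$$

In total, we need $(R_{t+1}+1+2h)\,p_{t+1}=O(z^{0.7625})=o(p_t)$ legs, so we can choose them all distinct. Lemma 5.3 yields the spider for $t+1$. ∎

## 6 Main Result: Almost Evasiveness from a Sparse Witness

It remains to observe that deep spiders have small bandwidth.

**Lemma 6.1.** *Consider an $n$-vertex spider of depth $R$ with blocks of size $m$ and with $r$ vertices outside the blocks. Its bandwidth is at most $2(n/R+m+r)$.*

*Proof.* Split the $p$ legs into groups $1,\dots,R$ of at most $\lceil p/R\rceil$ legs each. Give the center height $0$, and give level $i$ of a leg in group $j$ height $\min(i,j)$. The heights of adjacent vertices differ by at most one.

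The blocks of height $j$ are exactly those of group $j$. Hence each height is taken by at most $\lceil p/R\rceil m+r\le n/R+m+r$ vertices. Ordering the vertices by height yields the claim. ∎

*Proof of Main Theorem 1.* Choose an integer $K\ge3$ with $2/K\le\varepsilon$, and then an integer $t$ with $R_t\ge30K^2$. Both depend only on $\varepsilon$. Let $n$ be sufficiently large and suppose that $D(\Phi,n)<(1-\varepsilon)\binom n2$.

By Lemma 5.5, some spider with $p_t$ legs, depth $R_t$, and blocks of size $m_t$ is a witness. By (1), we have $m_t+r_t=o(n)$. Hence Lemma 6.1 bounds the bandwidth of this witness by $3n/R_t\le n/(10K^2)$. Theorem 4.3 now gives
$$D(\Phi,n)\ge\Big(1-\frac2K\Big)\binom n2\ge(1-\varepsilon)\binom n2,$$
a contradiction. ∎

## References

- [BBKN10] L. Babai, A. Banerjee, R. Kulkarni, and V. Naik. Evasiveness and the distribution of prime numbers. *STACS*, 2010.
- [BBLSW99] E. Babson, A. Björner, S. Linusson, J. Shareshian, and V. Welker. Complexes of not $i$-connected graphs. *Topology* 38, 1999.
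- [BHP01] R. C. Baker, G. Harman, and J. Pintz. The difference between consecutive primes, II. *Proc. London Math. Soc.* 83, 2001.
- [CKS01] A. Chakrabarti, S. Khot, and Y. Shi. Evasiveness of subgraph containment and related properties. *SIAM J. Comput.* 31, 2001.
- [DMW24] S. Döring, D. Marx, and P. Wellnitz. Counting small induced subgraphs with edge-monotone properties. *STOC*, 2024. arXiv:2311.08988.
- [FKW02] E. Friedgut, J. Kahn, and A. Wigderson. Computing graph properties by randomized subcube partitions. *RANDOM*, 2002.
- [KK80] D. J. Kleitman and D. J. Kwiatkowski. Further results on the Aanderaa–Rosenberg conjecture. *J. Combin. Theory Ser. B* 28, 1980.
- [KSS84] J. Kahn, M. Saks, and D. Sturtevant. A topological approach to evasiveness. *Combinatorica* 4, 1984.
- [KT10] T. Korneffel and E. Triesch. An asymptotic bound for the complexity of monotone graph properties. *Combinatorica* 30, 2010.
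- [Oli75] R. Oliver. Fixed-point sets of group actions on finite acyclic complexes. *Comment. Math. Helv.* 50, 1975.
- [RS20] M. Roth and J. Schmitt. Counting induced subgraphs: a topological approach to #W[1]-hardness. *Algorithmica* 82, 2020.
- [RV76] R. L. Rivest and J. Vuillemin. On recognizing graph properties from adjacency matrices. *Theoret. Comput. Sci.* 3, 1976.
- [Shp14] I. E. Shparlinski. Evasive properties of sparse graphs and some linear equations in primes. *Theoret. Comput. Sci.*, 2014. arXiv:1304.0188.
- [Smi41] P. A. Smith. Fixed-point theorems for periodic transformations. *Amer. J. Math.* 63, 1941.
- [ST13] R. Scheidweiler and E. Triesch. A lower bound for the complexity of monotone graph properties. *SIAM J. Discrete Math.* 27, 2013.
- [SW26] X. Sun and C. Wang. An $\Omega(n^{3/2})$ randomized query lower bound for monotone graph properties. arXiv:2612.06110, 2026.
- [Tri96] E. Triesch. On the recognition complexity of some graph properties. *Combinatorica* 16, 1996.
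- [Yao88] A. C.-C. Yao. Monotone bipartite graph properties are evasive. *SIAM J. Comput.* 17, 1988.
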